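\documentclass{amsart}
\usepackage{amsmath,amssymb,tikz-cd,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}[equation]{Question}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
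\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}
\newcommand{\prim}{\mathrm{prim}}

\title{A Beauville--Donagi theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $m\geq2$, we realize a locally complete family of polarized hyperk\"ahler manifolds of K3$^{[m+1]}$ type as varieties of $m$-planes on Fano manifolds of dimension $4m$ and index three. The Pl\"ucker polarization has square $2m(4m-1)$ and divisibility $2m$, and every line on the Fano manifold lies in exactly one of the $m$-planes. The case $m=1$ is the theorem of Beauville and Donagi on cubic fourfolds. The Fano manifolds are those found by Flapan, Macr\`i, O'Grady and Sacc\`a in fixed loci of antisymplectic involutions.
\end{abstract}

\maketitle

\section{Introduction}

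Beauville and Donagi proved in \cite{BD} that the variety of lines on a smooth cubic fourfold is hyperk\"ahler. Their construction has three notable features:
\begin{enumerate}
\item[({\bf HS})] the hyperk\"ahler manifold is a component of the Hilbert scheme of a Fano manifold;
\item[({\bf LC})] the resulting polarized family is locally complete;
\item[({\bf AJ})] its primitive second cohomology comes from the Fano manifold through an Abel--Jacobi map.
\end{enumerate}
Finding geometric descriptions of further locally complete families is a longstanding problem; see \cite[Section 1.7]{Beauville}, \cite[Section 3]{OGsurvey} and \cite[Section 5]{Fatighenti}. We consider the following form of it.

\begin{question}\label{question}
Do families of hyperk\"ahler manifolds satisfying $\mathrm{(}${\bf HS}$\mathrm{)}$, $\mathrm{(}${\bf LC}$\mathrm{)}$ and $\mathrm{(}${\bf AJ}$\mathrm{)}$ exist in every even dimension greater than four?
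\end{question}

Several other locally complete families are known in dimensions four and six \cite{IR,OG06,DV,IKKR}. De Jong and Starr constructed holomorphic two-forms on spaces of rational curves on cubic fourfolds \cite{dJS}. Twisted cubics do lead to a hyperk\"ahler eightfold \cite{LLSvS}, but only after the fibers of a $\bP^2$-fibration and a divisor are contracted. In unbounded dimension, locally complete families have been obtained as moduli spaces of stable complexes in Kuznetsov components \cite{BLMNPS,PPZ}. We know of no earlier family of dimension greater than four satisfying both ({\bf HS}) and ({\bf LC}).

We answer Question~\ref{question} affirmatively, using linear spaces. Let $\cM_m$ be the $20$-dimensional moduli space of hyperk\"ahler manifolds $X$ of K3$^{[4m]}$ type with a polarization $\lambda=c_1(L)$ of square $2$ and divisibility $2$. Such an $X$ carries an antisymplectic involution. Flapan, Macr\`i, O'Grady and Sacc\`a showed that one component $Y$ of the fixed locus is a Fano manifold of dimension $4m$, with $\omega_Y\cong L^{-3}|_Y$ \cite{FMOS1,FMOS2}. When $m=1$, it is a cubic fourfold.

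A \emph{$k$-plane} in $Y$ is a subvariety $\Pi\cong\bP^k$ with $L|_\Pi\cong\cO(1)$. The $k$-planes form an open subscheme $F_k(Y)$ of the Hilbert scheme. Its \emph{Pl\"ucker class} is the first Chern class of the bundle with fibers $H^0(\Pi,L)$. The universal line defines the Abel--Jacobi map
\[
\alpha\colon H^4(Y,\bQ)\to H^2(F_1(Y),\bQ).
\]

\begin{theorem}\label{thm:main}
Let $m\geq2$, let $(X,\lambda)\in\cM_m$ be general, and let $Y\subset X$ be the Fano manifold above. Then $F_m(Y)$ has a connected component $F$, equal to all of $F_m(Y)$ if $m\geq4$, such that:
\begin{enumerate}
\item[({\bf HS})] $F$ is a projective hyperk\"ahler manifold of K3$^{[m+1]}$ type. Its Pl\"ucker class $g$ is primitive and ample, of square $2m(4m-1)$ and divisibility $2m$. Every line in $Y$ lies in a unique $m$-plane parametrized by $F$, and this makes $F_1(Y)$ a $\Gr(2,m+1)$-bundle over $F$.
\item[({\bf LC})] There is a Hodge isometry $H^2(F,\bZ)_\prim\cong H^2(X,\bZ)_\prim$, and the pairs $(F,g)$ form a locally complete family.
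\item[({\bf AJ})] The image of $\alpha$ contains the pullback of $H^2(F,\bQ)_\prim$.
\end{enumerate}
\end{theorem}

The first cases are listed below, starting from that of \cite{BD}.
\begin{center}
\begin{tabular}{c|cccc}
$m$ & $\dim Y$ & $\dim F$ & $g^2$ & $\mathrm{div}(g)$\\ \hline
$1$ & $4$ & $4$ & $6$ & $2$\\
$2$ & $8$ & $6$ & $28$ & $4$\\
$3$ & $12$ & $8$ & $66$ & $6$\\
$4$ & $16$ & $10$ & $120$ & $8$
\end{tabular}
\end{center}
For $m=2,3$, we do not know whether $F_m(Y)$ has other components. We also do not give equations for $Y$, and we make no claim that these families are unirational.

To prove the theorem, we specialize $X$ to a moduli space of stable objects on a K3 surface of large degree, where the involution is induced by a duality $D$. A second moduli space, with the same primitive Hodge structure, parametrizes objects $A$ for which the non-split extensions of $DA$ by $A$ are points of $X$. The duality splits $\Ext^1(DA,A)$ into two eigenspaces. The main point is that one of them has dimension $m+1$ for \emph{every} $A$, although the dimension of $\Ext^1(DA,A)$ may jump. Its projectivization is the $m$-plane attached to $A$.

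The duality is the reflection functor used by Markman \cite{Markman} and O'Grady \cite{OG05}. Its action on spaces of extensions is in the spirit of the study of fixed loci under flops in \cite{FMOS1}. For cubic fourfolds, the modular descriptions of $F$ and $X$ are given in \cite{LPZ}.

\subsection*{Outline}
Section~\ref{sec:prelim} collects the results we need on involutions and on moduli of stable objects. In Section~\ref{sec:model}, we construct the special members of $\cM_m$ and identify $Y$ as a moduli space of self-dual objects. In Section~\ref{sec:planes}, we study the linear spaces on these special $Y$. We deform to the general case in Section~\ref{sec:general}. We work over $\bC$, all functors are derived, and $\bP(V)$ parametrizes lines in $V$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Antisymplectic involutions}
Squares and divisibilities of classes on a hyperk\"ahler manifold refer to the Beauville--Bogomolov--Fujiki form. The space $\cM_m$ is irreducible \cite[Proposition 3.2]{Apostolov}. By the Torelli theorem, each $(X,\lambda)\in\cM_m$ has a unique involution $\tau$ acting on $H^2(X,\bZ)$ by $x\mapsto-x+(x,\lambda)\lambda$; see \cite[Section 1.2]{FMOS1}. Its fixed locus is smooth and Lagrangian.

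\begin{theorem}[{\cite[Main Theorem]{FMOS1}, \cite[Theorem 1.3]{FMOS2}}]\label{thm:FMOS}
The fixed locus $\Fix(\tau)$ has exactly two connected components. One of them, $Y$, satisfies $\omega_Y\cong L^{-3}|_Y$.
\end{theorem}

\subsection{Moduli spaces of stable objects}
Let $S$ be a projective K3 surface. Its Mukai lattice $\widetilde H(S,\bZ)$ has the pairing
\[
\big((r,c,z),(r',c',z')\big)=c\cdot c'-rz'-r'z,
\]
so that $\chi(E,E')=-(v(E),v(E'))$. Let $N\subset\widetilde H(S,\bZ)$ be the algebraic part.

For a variety $T$, write $p\colon S\times T\to T$ and $q\colon S\times T\to S$ for the projections. Given a perfect complex $\cE$ on $S\times T$ and $x\in\widetilde H(S,\bZ)$, put
\[
\nu_\cE(x)=p_*\big(q^*(x^\vee\sqrt{\td_S})\cdot\ch\cE\big)\in H^*(T,\bQ),
\]
and let $\mu_\cE(x)$ be its component in $H^2(T,\bQ)$. For $x=v(G)$, these are the Chern character and first Chern class of $\RHom_p(q^*G,\cE)$.

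Let $\Stab^\dagger(S)$ be Bridgeland's component of the space of stability conditions $\sigma=(Z,\cP)$. We use the following facts from \cite[Theorem 1.1, Lemma 6.2, Sections 10--11]{Bridgeland}.
\begin{itemize}
\item The map $\sigma\mapsto Z$ makes $\Stab^\dagger(S)$ a covering space of a connected component of the set of $Z=(\Omega,-)$ for which the real and imaginary parts of $\Omega\in N_\bC$ span a positive plane orthogonal to no $(-2)$-class of $N$.
\item For $H$ ample and $y>0$, there is a standard stability condition $\sigma_{\beta,y}$ with $\Omega=\exp((\beta+iy)H)$, provided no spherical sheaf has central charge in $\bR_{\leq0}$.
\item A stability condition with $Z$ as above, for which all skyscraper sheaves are stable of the same phase, is determined by $Z$ up to an even shift.
\end{itemize}
Moreover, $E$ is $\sigma_{\beta,y}$-stable if and only if $E^\vee$ is $\sigma_{-\beta,y}$-stable \cite[Proposition 2.11]{BM2}. The next theorem builds on work of Mukai, O'Grady and Yoshioka.

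\begin{theorem}[\cite{BM1}]\label{thm:BM}
Let $\sigma\in\Stab^\dagger(S)$, and let $w\in N$ be primitive with $w^2=2n-2\geq2$. Suppose all $\sigma$-semistable objects of class $w$ are stable. Then those of a given phase form a projective hyperk\"ahler manifold $M(w)$ of K3$^{[n]}$ type. If $(w,N)=\bZ$, there is a universal object $\cE$, and:
\begin{enumerate}
\item $\mu_\cE\colon w^\perp\to H^2(M(w),\bZ)$ is a Hodge isometry;
\item the divisor class whose degree on each curve $C$ is $-\im\big(Z(q_*\cE|_{S\times C})/Z(w)\big)$ is ample.
\end{enumerate}
\end{theorem}

\section{Fano manifolds of self-dual objects}\label{sec:model}

Fix $m\geq2$ and an integer $s\geq6m$ with $\gcd(2s+1,4m-1)=1$. There are infinitely many such $s$. Let $S$ be a K3 surface with
\[
\Pic(S)=\bZ H,\qquad H^2=2d,\qquad d=s^2+s+m.
\]
The classes $(s+1,H,s)$ and $(s,H,s+1)$ span a positive definite lattice $\Lambda\subset N$ with Gram matrix
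\begin{equation}\label{eq:gram}
\begin{pmatrix}2m&2m-1\\2m-1&2m\end{pmatrix}.
\end{equation}
For a perfect complex $E$ on $S$, or more generally on $S\times T$, define
\[
DE=\fib(p^*p_*E\to E)^\vee,
\]
where $\fib$ is the cone shifted by $[-1]$. Up to shift, $D$ is the spherical twist in $\cO_S$ followed by the derived dual, so it is an anti-autoequivalence. It acts on the Mukai lattice by $D(r,c,z)=(z,c,r)$, which is the reflection in $(1,0,-1)\in\Lambda$. We prove:

\begin{theorem}\label{thm:model}
There are a stability condition $\sigma$ and a basis $a,b$ of $\Lambda$, with Gram matrix \eqref{eq:gram} and $Da=b$, for which the following holds. Put $v=a+b$ and $h=b-a$. Then $X=M(v)$ has a universal object $\cE$, the class $\lambda=\mu_\cE(h)$ is a polarization with $(X,\lambda)\in\cM_m$, and $\tau([E])=[DE]$.
\end{theorem}

We call these members of $\cM_m$ \emph{special}. We prove the theorem in Section~\ref{subsec:lattice}. In Section~\ref{subsec:pairing}, we attach a sign to each self-dual object and show that it distinguishes the two components of $\Fix(\tau)$.

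\subsection{Lattice theory and stability}\label{subsec:lattice}

\begin{lemma}\label{lem:sigma}
There is $\sigma=(Z,\cP)\in\Stab^\dagger(S)$ such that $Z$ is the orthogonal projection to $\Lambda_\bR$ followed by an isometry $\Lambda_\bR\cong\bC$, and
\[
Z\circ D=\overline Z,\qquad D(\cP(\phi))=\cP(-\phi)\quad\text{for all }\phi.
\]
\end{lemma}

\begin{proof}
Let $D$ act on stability conditions by sending $(Z,\cP)$ to the one with central charge $\overline{Z\circ D}$ and slicing $\phi\mapsto D(\cP(-\phi))$. Consider the arc
\[
\zeta=\beta+iy,\qquad|\zeta|^2=\frac1d,\qquad y>0,\qquad0<\beta\leq\beta_0=\frac{2s+1}{2d},
\]
and set $Z_\beta=\zeta^{-1}(\exp(\zeta H),-)$. Since $D\exp(\zeta H)=d\zeta^2\exp(\bar\zeta H)$, we have $Z_\beta\circ D=\overline{Z_\beta}$.

The kernel of $Z_\beta$ in $N_\bR$ is spanned by $(1,\beta H,1)$. If it contains a $(-2)$-class $(r,cH,r)$, then $r^2=dc^2+1$ with $c\neq0$, so $\beta^2\geq1/(d+1)$. However, $m\geq2$ gives
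\[
\beta_0^2=\frac{4d-4m+1}{4d^2}<\frac1{d+1}.
\]
Hence the path $Z_\beta$ lifts to $\Stab^\dagger(S)$, and a lift that is $D$-invariant at one point is $D$-invariant everywhere.

Take $\beta=1/n$ with $n$ a large integer. A spherical class of positive rank and slope $\pm\beta$ has rank $r\geq n$, and its standard central charge is $(dr^2y^2-1)/r>0$. So $\sigma_{\beta,y}$ and $\sigma_{-\beta,y}$ exist. The ideal sheaf $I_x$ of a point lies in the heart of $\sigma_{-\beta,y}$ and has no subobject of phase one. The imaginary part of its central charge is $2dy/n$, the least positive value possible. Thus $I_x$ is stable, and the objects $D\cO_x=I_x^\vee$ are $\sigma_{\beta,y}$-stable, all of the same phase.

Rotate $\sigma_{\beta,y}$ to a stability condition $\sigma'$ with central charge $Z_\beta$. The skyscraper sheaves are stable for both $\sigma'$ and $D^{-1}\sigma'$, so these differ by an even shift. Since $D$ reverses shifts, some shift of $\sigma'$ is $D$-invariant. Continue it along the path $\pm Z_\beta$ to $\beta_0$. The vector $(1,\beta_0H,1)$ is orthogonal to $\Lambda$, and $Z_{\beta_0}$ is conformal on $\Lambda_\bR$ because $\exp(\zeta H)$ is isotropic. It remains to rescale by a positive number.
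\end{proof}

From now on, stability refers to $\sigma$. Choose the signs in
\[
v=\pm(2s+1,2H,2s+1),\qquad h=\pm(1,0,-1)
\]
so that $Z(v)>0$ and $Z(h)=i\sqrt2$, and put $a=(v-h)/2$ and $b=(v+h)/2$. This is a basis of $\Lambda$ with Gram matrix \eqref{eq:gram}, and
\[
Da=b,\qquad v^2=8m-2,\qquad h^2=2,\qquad(h,a)=-1,\qquad(h,b)=1.
\]
We have $\im Z(x)=(h,x)/\sqrt2$. Write $Z(b)=\sqrt{2m}\,e^{i\pi\theta}$ with $0<\theta<1/2$. Objects of $M(a)$, $M(v)$ and $M(b)$ will have phases $-\theta$, $0$ and $\theta$, respectively.

The next lemma is the reason for taking $s$ large. The lattice-point argument in its second part is also used in \cite{LLPZ}.

\begin{lemma}\label{lem:small}
Put $\rho=3\sqrt{2m}$.
\begin{enumerate}
\item A stable object $E$ with $|Z(E)|\leq\rho$ has class in $\Lambda$.
\item Let $E_1,E_2$ be stable objects whose classes form a basis of $\Lambda$. Assume that $0<\phi(E_2)-\phi(E_1)<1$ and $|Z(E_1)|+|Z(E_2)|\leq\rho$. Then every non-split extension $E_1\to E\to E_2$ is stable.
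\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $N$ is generated by $\Lambda$ and $(0,0,1)$; in particular $\Lambda$ is primitive. Comparing discriminants, any $x\in N\setminus\Lambda$ satisfies
\[
x^2\leq|Z(x)|^2-\frac{2d}{4m-1}.
\]
Stable objects have $v(E)^2\geq-2$, while $s\geq6m$ gives $2d/(4m-1)>\rho^2+2$. This proves (1).

In (2), the stable factors of $E$ have phases between $\phi(E_1)$ and $\phi(E_2)$. Their central charges add up to $Z(E)$, so they lie in the parallelogram spanned by $Z(E_1)$ and $Z(E_2)$. By (1), they are vertices of it. If $E$ is not stable, its first Harder--Narasimhan factor is therefore a stable object $E_2'$ of the same class and phase as $E_2$. As $\Hom(E_2',E_1)=0$, the composite $E_2'\to E\to E_2$ is nonzero. It is then an isomorphism, and the extension splits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
By Lemma~\ref{lem:small}(1), semistable objects of class $a$, $b$ or $v$ are stable. We have $(a,N)=(b,N)=\bZ$ since $s$ and $s+1$ are coprime. Also $(v,N)=\bZ$, since $2s+1$ is coprime to $4d=(2s+1)^2+4m-1$. So Theorem~\ref{thm:BM} applies to each $w\in\{a,b,v\}$. Its second part says that
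\begin{equation}\label{eq:ample}
\mu(w')\text{ is ample on }M(w)\quad\text{if }w'\in\Lambda\text{ and }Z(w')\in i\bR_{>0}\,Z(w).
\end{equation}
Hence $X=M(v)$ is of K3$^{[4m]}$ type, and $\lambda=\mu_\cE(h)$ is ample of square $2$. Its divisibility is $2$, because $(h,x)=2(b,x)$ for $x\in v^\perp$.

By Lemma~\ref{lem:sigma}, $D$ induces an automorphism of $X$. For any family $\cE$, Grothendieck--Riemann--Roch gives
\begin{equation}\label{eq:muD}
\mu_{D\cE}(x)=-\mu_\cE(Dx).
\end{equation}
Since $-Dx=-x+(x,h)h$, this automorphism acts on $H^2(X,\bZ)$ as $\tau$ does. An automorphism of a manifold of K3$^{[n]}$ type is determined by this action, so it equals $\tau$.
\end{proof}

\subsection{The sign of a self-dual object}\label{subsec:pairing}

For objects on $S$, or families on $S\times T$, set
\[
Q(E,E')=\RHom_p(DE,E')=\fib\big(p_*E\otimes p_*E'\to p_*(E\otimes E')\big).
\]
This is covariant in both variables, with $Q(f,f')(u)=f'\circ u\circ Df$. Exchanging the tensor factors gives a natural symmetry $Q(E,E')\cong Q(E',E)$. By Yoneda's lemma, it follows that $D^2\cong\mathrm{id}$.

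Let $t$ be this symmetry if $h=(1,0,-1)$, and its negative otherwise. Write
\[
Q(E,E)=Q^+(E)\oplus Q^-(E)
\]
for the decomposition into eigencomplexes of $t$. As with symmetric and exterior squares, we have $Q^\pm(E[-1])=Q^\mp(E)[-2]$. Likewise, a triangle $E_1\to E\to E_2$ induces a filtration of $Q^\pm(E)$ whose graded pieces, from subobject to quotient, are
\begin{equation}\label{eq:filtration}
Q^\pm(E_1),\qquad Q(E_1,E_2),\qquad Q^\pm(E_2).
\end{equation}

\begin{lemma}\label{lem:RR}
Let $\cE$ be a family of objects of class $w$ over a smooth projective variety. Then
\[
\rk Q^\pm(\cE)=\frac{-(Dw,w)\pm3(h,w)}2,\qquad c_1(Q^\pm(\cE))=\mu_\cE(Dw\mp3h).
\]
\end{lemma}

\begin{proof}
The complex $Q(\cE,\cE)$ has rank $-(Dw,w)$. By the K\"unneth formula and \eqref{eq:muD}, its first Chern class is $\mu_\cE(Dw)-\mu_{D\cE}(w)=2\mu_\cE(Dw)$.

The symmetric part minus the antisymmetric part has class $\psi^2p_*\cE-p_*\psi^2\cE$ in $K$-theory, where $\psi^2$ is the Adams operation. Write $w=(r,c,z)$ and $h_0=(1,0,-1)$, and let $o$ be the class of a point of $S$. This difference has rank
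\[
(r+z)-\big(2r+4(z-r)\big)=3(h_0,w)
\]
and first Chern class
\[
2p_*(\ch_3\cE+2o\ch_1\cE)-p_*(8\ch_3\cE+4o\ch_1\cE)=-6p_*\ch_3\cE=-6\mu_\cE(h_0).
\]
By the choice of $t$, the class $[Q^+]-[Q^-]$ has rank $3(h,w)$ and first Chern class $-6\mu_\cE(h)$.
\end{proof}

For $[E]\in\Fix(\tau)$, the space $H^0Q(E,E)$ is spanned by an isomorphism $u\colon DE\to E$. The \emph{sign} $\varepsilon$ of $E$ is defined by $t(u)=\varepsilon u$. It is locally constant on $\Fix(\tau)$. Composition with $u$ identifies $\RHom(E,E)$ with $Q(E,E)$.

\begin{lemma}\label{lem:tangent}
Let $W$ be a component of $\Fix(\tau)$ of sign $\varepsilon$, and let $[E]\in W$. Then
\[
T_{[E]}W=H^1Q^{-\varepsilon}(E),\qquad\Ext^2(E,E)=H^2Q^{-\varepsilon}(E),
\]
and $K_W=3\varepsilon\lambda|_W$ in $H^2(W,\bQ)$.
\end{lemma}

\begin{proof}
A first order deformation $\xi\in\Ext^1(E,E)$ is tangent to $W$ if and only if $u$ extends over it. The obstruction to extending $u$ is
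\[
Q(1,\xi)u+Q(\xi,1)u=(1+\varepsilon t)(\xi\circ u),
\]
which gives the first claim. Since $W$ is Lagrangian, both eigenspaces in $H^1Q(E,E)$ have dimension $4m$. By Lemma~\ref{lem:RR}, $Q^+(E)$ and $Q^-(E)$ have the same Euler characteristic. So $H^0$ and $H^2$ have opposite signs.

Over $W$, let $J$ be the line bundle $\cH^0Q(\cE,\cE)$. We have shown that
\[
[Q^\varepsilon(\cE)]-[Q^{-\varepsilon}(\cE)]=[J]\cdot\big([T_W]-[\Omega_W]\big).
\]
Taking first Chern classes gives $-6\varepsilon\lambda|_W=-2K_W$.
\end{proof}

Now let $[A]\in M(a)$ and $B=DA$. By stability and Serre duality, $Q(A,A)=\RHom(B,A)$ lives in degrees $1$ and $2$, and $Q(B,B)\cong\RHom(A,B)$ lives in degrees $0$ and $1$. A nonzero class
\[
e=e^++e^-\in\Ext^1(B,A)=H^1Q^+(A)\oplus H^1Q^-(A)
\]
defines an extension $A\to E_e\to B$. By Lemma~\ref{lem:small}(2), it is a point of $X$. In the filtration \eqref{eq:filtration} of $Q^\pm(E_e)$, the middle piece is $\RHom(B,B)$, and
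\begin{equation}\label{eq:connecting}
\text{the connecting map }\Hom(B,B)\to H^1Q^\pm(A)\text{ has image }\bC e^\pm.
\end{equation}

\begin{proposition}\label{prop:Y}
The Fano manifold $Y$ is the locus of fixed points of sign $-1$. If $e^-=0$, then $[E_e]\in Y$.
\end{proposition}

\begin{proof}
If $e^\pm=0$, then by \eqref{eq:connecting} the identity of $B$ lifts to a nonzero element of $H^0Q^\pm(E_e)$. So $E_e$ is a fixed point of sign $\pm1$. By Theorem~\ref{thm:FMOS} and Lemma~\ref{lem:tangent}, $Y$ has sign $-1$. As there are only two components, it suffices to find a fixed point of sign $+1$. For this, it is enough that $H^1Q^-(A)\neq0$ for some $A$.

Let $\cA$ be a universal object for $M(a)$. The complex $Q^-(\cA)$ has rank $-(m-2)$, which settles the case $m\geq3$. If $m=2$, then $b+3h$ is a nonzero element of $a^\perp$, so $c_1(Q^-(\cA))\neq0$. Hence some $Q^-(A)$ is not acyclic, and its $H^1$ and $H^2$ have the same positive dimension.
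\end{proof}

\section{Linear spaces on the special Fano manifolds}\label{sec:planes}

We keep the notation of Section~\ref{sec:model}, and prove:

\begin{theorem}\label{thm:special}
Let $(X,\lambda)$ be special, and let $F=M(a)$.
\begin{enumerate}
\item $F$ is a connected component of $F_m(Y)$, and each $m$-plane $P$ that it parametrizes satisfies $H^1(P,N_{P/Y})=0$.
\item Every morphism $f\colon\bP^1\to Y$ of $\lambda$-degree one is an embedding with $H^1(f^*T_Y)=0$. The relative Grassmannian of lines in the $m$-planes of $F$ maps isomorphically to $F_1(Y)$.
\item The Pl\"ucker class of $F$ is $g=\mu_\cA(a+2mh)$. It is primitive and ample, of square $2m(4m-1)$ and divisibility $2m$.
\item The image of $\alpha$ contains the pullback of $H^2(F,\bQ)_\prim$.
\end{enumerate}
\end{theorem}

We construct the $m$-planes in Section~\ref{subsec:extensions} and classify the lines in Section~\ref{subsec:lines}. The cohomological statements are proved in Section~\ref{subsec:cohomology}.

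\subsection{Self-dual extensions}\label{subsec:extensions}

Let $[A]\in M(a)$ and $B=DA$. The following vanishing is the key step.

\begin{proposition}\label{prop:vanishing}
We have $H^0Q^-(B)=0$ and $H^2Q^+(A)=0$. In particular, $V_A=H^1Q^+(A)$ has dimension $m+1$.
\end{proposition}

\begin{proof}
The element $\eta=t(\mathrm{id}_B)\in H^0Q(B,A)$ is an isomorphism $DB\to A$. Thus $\varphi\mapsto\varphi\circ\eta$ identifies $\Hom(A,B)$ with $H^0Q(B,B)$, and naturality of $t$ gives $t(\varphi\circ\eta)=D\varphi$. Also, $H^2Q(A,A)$ is Serre dual to $\Hom(A,B)$. We may therefore assume $\Hom(A,B)\neq0$.

Take any nonzero $\varphi\colon A\to B$, and form the triangle
\[
B[-1]\to C\to A\xrightarrow{\ \varphi\ }B.
\]
By Lemma~\ref{lem:small}(2), $C$ is stable of class $-h$ and phase $-1/2$. So $DC$ and $C[1]$ are both stable of class $h$ and phase $1/2$. Lemma~\ref{lem:RR} gives
\[
\chi(Q^+(C))-\chi(Q^-(C))=-6.
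\]
If $DC\not\cong C[1]$, the cohomology of $Q(C,C)$ has total dimension $h^2=2$, which is too small. Hence $DC\cong C[1]$, and $Q(C,C)$ has cohomology of dimensions $1,4,1$ in degrees $1,2,3$. The value $-6$ now determines all the signs. In particular,
\begin{equation}\label{eq:C}
H^1Q^-(C)=H^3Q^-(C)=0.
\end{equation}
The graded pieces \eqref{eq:filtration} of $Q^-(C)$ are
\[
Q^+(B)[-2],\qquad Q(B,A)[-1],\qquad Q^-(A).
\]

In degree one, the middle piece is spanned by $\eta$. Since $H^0Q^-(A)=0$, \eqref{eq:C} forces $\eta$ to have nonzero image in $H^0Q^+(B)$. Up to a nonzero scalar, that image is $(\varphi\circ\eta)^+$. So every nonzero element of $H^0Q(B,B)$ has nonzero $+$ component, which means $H^0Q^-(B)=0$. In particular, $D\varphi=\varphi\circ\eta$.

In degree three, the middle piece is one-dimensional. Since $H^2Q^+(B)=0$, \eqref{eq:C} forces $H^2Q^-(A)$ to map onto it. Thus the $t$-equivariant map
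\[
H^2Q(A,A)\to H^2Q(A,B)\oplus H^2Q(B,A),\qquad\xi\mapsto(\varphi\circ\xi,\ \xi\circ\varphi\circ\eta),
\]
is nonzero on $H^2Q^-(A)$. By Serre duality, its kernel is the hyperplane $\varphi^\perp$. A $t$-invariant hyperplane contains one of the two eigenspaces, so $H^2Q^+(A)\subset\varphi^\perp$. This holds for every $\varphi$, and therefore $H^2Q^+(A)=0$.

Finally, $\chi(Q^+(A))=-(m+1)$ by Lemma~\ref{lem:RR}.
\end{proof}

On $S\times\bP(\Ext^1(B,A))$ there is a universal extension
\begin{equation}\label{eq:universal}
A\boxtimes\cO(1)\to\cE\to B\boxtimes\cO.
\end{equation}
It defines a morphism $j\colon\bP(\Ext^1(B,A))\to X$. Since $(h,a)=-1$, we have $j^*L\cong\cO(1)$, so $j$ is finite.

\begin{proposition}\label{prop:embedding}
As a set, $j^{-1}(Y)=\bP(V_A)$. The restriction of $j$ embeds $\bP(V_A)$ as an $m$-plane $P_A\subset Y$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:Y} shows that $j(\bP(V_A))\subset Y$. If $e^-\neq0$, then \eqref{eq:connecting} and the vanishing of $H^0Q^-(B)$ give $H^0Q^-(E_e)=0$, so $[E_e]\notin Y$.

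Let $E=E_e$ with $0\neq e\in V_A$. We claim that $\Hom(A,E)=\bC$. Take a nonzero $f\colon A\to E$. The map $Q(Df,Df)$ sends $H^0Q(DE,DE)=H^0Q^-(DE)$ into $H^0Q^-(B)=0$. In other words, the composite
\[
A\xrightarrow{\ f\ }E\cong DE\xrightarrow{\ Df\ }B
\]
vanishes. The cone of $f$ therefore has a nonzero map to $B$. This cone is a non-split extension of $A[1]$ by $E$, so it is stable of phase $\theta$ by Lemma~\ref{lem:small}(2). Hence it is isomorphic to $B$, and $f$ determines a point of $j^{-1}([E])$. As $A$ and $E$ are simple, this point determines $f$ up to a scalar. The fiber $j^{-1}([E])$ is finite, so the claim follows.

The claim shows that $j$ is injective on $\bP(V_A)$. Its differential at $[e]$ is induced by
\[
\Ext^1(B,A)\to\Ext^1(B,E)\to\Ext^1(E,E).
\]
The first map has kernel $\bC e$. The second is injective because $\Hom(E,E)\to\Hom(A,E)$ is surjective. So $j|_{\bP(V_A)}$ is an embedding.
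\end{proof}

\begin{lemma}\label{lem:normal}
Let $P=P_A$, and let $\Pi\subset P$ be a linear subspace of positive dimension. Then $H^1(\Pi,T_Y|_\Pi)=H^1(\Pi,N_{\Pi/Y})=0$. Moreover, $h^0(P,N_{P/Y})=2m+2$.
\end{lemma}

\begin{proof}
Restrict \eqref{eq:universal} to $P$. The filtration \eqref{eq:filtration} shows that $\cH^0Q^-(\cE)\cong\cO(1)$. Put $R=Q^+(\cE)\otimes\cO(-1)$. By Lemma~\ref{lem:tangent}, its nonzero cohomology sheaves are $\cH^1R=T_Y|_P$ and $\cH^2R\cong\cO$. By Proposition~\ref{prop:vanishing}, its graded pieces are
\[
V_A\otimes\cO(1)[-1],\qquad\RHom(B,B)\otimes\cO,\qquad Q^+(B)\otimes\cO(-1).
\]
Let $R'$ be the part formed by the first two. The connecting map $\cO\to V_A\otimes\cO(1)$ is that of the Euler sequence. Hence $\cH^2R'\cong\cO$, and there is an exact sequence
\[
0\to T_P\to\cH^1R'\to\Ext^1(B,B)\otimes\cO\to0.
\]
Since $H^2Q^+(B)=0$, the map $\cH^2R'\to\cH^2R$ is a surjection of line bundles, hence an isomorphism. We obtain an exact sequence of vector bundles
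\[
0\to H^0Q^+(B)\otimes\cO(-1)\to\cH^1R'\to T_Y|_P\to H^1Q^+(B)\otimes\cO(-1)\to0.
\]
The bundle $\cO_\Pi(-1)$ has no cohomology, so $T_Y|_\Pi$ and $(\cH^1R')|_\Pi$ have the same cohomology. This gives $H^1(T_Y|_\Pi)=0$ and $h^0(T_Y|_P)=h^0(T_P)+2m+2$. The statements on normal bundles follow, as $T_\Pi$ has no higher cohomology.
\end{proof}

\subsection{Lines}\label{subsec:lines}

We recover $A$ from a line by pushing the universal object forward to $S$. The same pushforward appears in the positivity lemma of \cite{BM1}.

\begin{proposition}\label{prop:lines}
Let $f\colon\bP^1\to X$ have $\lambda$-degree one. There are unique $[A]\in M(a)$ and $[B]\in M(b)$ such that $f$ is given by an extension
\[
A\boxtimes\cO(1)\to\cE\to B\boxtimes\cO
\]
on $S\times\bP^1$. If $f(\bP^1)\subset Y$, then $B\cong DA$, and $f$ is an isomorphism onto a line in $P_A$.
\end{proposition}

\begin{proof}
Let $\cE$ be the pullback of the universal object, and put $G_k=q_*(\cE\otimes p^*\cO(k))$. Then $v(G_k)=v(G_0)+kv$. The degree condition says that $(h,v(G_k))=-1$.

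We first show that the stable factors of $G_k$ have phases in $(-1,0)$. Let $G$ be stable of phase at least $0$. The fibers of the perfect complex $\RHom_p(q^*G,\cE)$ on $\bP^1$ have no cohomology in negative degrees. The general fiber has none in degree zero either, since $f$ is nonconstant. The sheaf $\cH^0$ of this complex is torsion free, so it vanishes. Hence $\Hom(G,G_k)=0$. If instead $G$ is stable of phase at most $0$, the same argument and Grothendieck duality give
\[
\Hom(G_k,G[-1])=\Hom\big(\cE\otimes p^*\cO(k),\,G\boxtimes\omega_{\bP^1}\big)=0.
\]

Thus each stable factor of $G_k$ pairs negatively with $h$. These pairings are integers with sum $-1$, so $G_k$ is stable. For a suitable $k$, the real part of $Z(G_k)$ has absolute value at most $Z(v)/2$, and then $v(G_k)\in\Lambda$ by Lemma~\ref{lem:small}(1). It follows that $v(G_k)\in a+\bZ v$.

After twisting $\cE$, we may assume that $A=G_{-1}$ has class $a$. Then $B=G_{-2}[1]$ is stable of class $b$, and the resolution of the diagonal of $\bP^1$ gives the required triangle. Conversely, any such triangle identifies $A$ and $B[-1]$ with the members of the sequence $(G_k)$ of classes $a$ and $-b$. This proves uniqueness.

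Suppose $f(\bP^1)\subset Y$. Then $f$ is also given by $D\cE\otimes p^*\cO(1)$, which is an extension of $DA\boxtimes\cO$ by $DB\boxtimes\cO(1)$. By uniqueness, $B\cong DA$. The extension class in $\Ext^1(B,A)\otimes H^0(\cO(1))$ vanishes nowhere on $\bP^1$, since the fibers of $\cE$ are stable. So $f$ is a linear embedding into $\bP(\Ext^1(B,A))$ followed by $j$, and we conclude by Proposition~\ref{prop:embedding}.
\end{proof}

\subsection{The polarization and the Abel--Jacobi map}\label{subsec:cohomology}

By Proposition~\ref{prop:vanishing}, the spaces $V_A$ form a vector bundle $\cV=Q^+(\cA)[1]$ of rank $m+1$ on $F=M(a)$. The universal extension
\begin{equation}\label{eq:global}
\cA\otimes\cO(1)\to\cE\to D\cA
\end{equation}
on $S\times\bP(\cV)$ gives a family of $m$-planes
\[
\begin{tikzcd}
\bP(\cV)\arrow[r]\arrow[d,"\pi"']&Y\subset X\\
F.
\end{tikzcd}
\]

\begin{proof}[Proof of Theorem~\ref{thm:special}]
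The induced morphism $F\to F_m(Y)$ is injective, because any line in $P_A$ determines $A$. By Lemma~\ref{lem:normal}, the target is smooth of dimension $2m+2=\dim F$ along the image. The morphism is therefore an open immersion. It is also proper, which proves (1).

Similarly, $\Gr(2,\cV)\to F_1(Y)$ is bijective by Proposition~\ref{prop:lines}, and its target is smooth by Lemma~\ref{lem:normal}. So it is an isomorphism, and (2) follows.

For (3), let $\xi=c_1(\cO_{\bP(\cV)}(1))$. By \eqref{eq:global} and \eqref{eq:muD}, the pullback of $\lambda$ to $\bP(\cV)$ is $\xi+2\pi^*\mu_\cA(h)$. By Lemma~\ref{lem:RR}, $c_1(\cV^\vee)=\mu_\cA(b-3h)$. Hence
\[
g=\mu_\cA\big(b-3h+2(m+1)h\big)=\mu_\cA(a+2mh).
\]
The vector $a+2mh$ is primitive and orthogonal to $a$, and its square is $2m(4m-1)$. Its coefficient on $b$ is positive, so $g$ is ample by \eqref{eq:ample}. For $x\in a^\perp$, we have $(a+2mh,x)=2m(h,x)$. Since $a$ and $h$ span a primitive sublattice of the unimodular lattice $\widetilde H(S,\bZ)$, some $x\in a^\perp$ has $(h,x)=1$. So the divisibility is $2m$.

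It follows that $H^2(F,\bZ)_\prim=\mu_\cA(\Lambda^\perp)$. Let $x\in\Lambda^\perp$, and let $\gamma\in H^4(Y,\bQ)$ be the degree four part of $\nu(x)$ for the universal object on $S\times Y$. As $\nu(x)$ has no component in degree zero, and $\mu(x)$ vanishes on $\bP(\cV)$ by \eqref{eq:muD}, the pullback of $\gamma$ is unchanged by twisting the universal object. We may thus compute it from \eqref{eq:global}. It equals $\xi\cdot\pi^*\mu_\cA(x)$ plus a class pulled back from $F$. Integrating along lines shows that $\alpha(\gamma)$ is the pullback of $\mu_\cA(x)$, which proves (4).
\end{proof}

\section{The general member}\label{sec:general}

It remains to deform Theorem~\ref{thm:special}. Embedding by a fixed large multiple of $\lambda$, we obtain a family containing every member of $\cM_m$, over a smooth irreducible open subset $T$ of a Hilbert scheme. The involutions $\tau$ are unique, so they fit together over $T$, and their fixed locus is smooth and projective over $T$. At a special point, the two components have canonical classes $-3\lambda$ and $3\lambda$ by Lemma~\ref{lem:tangent} and Proposition~\ref{prop:Y}. The Fano components therefore form a smooth projective family $\cY\to T$.

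\begin{lemma}\label{lem:dense}
The special points are Zariski dense in $T$.
\end{lemma}

\begin{proof}
The transcendental lattice of a special $X$ is that of $S$, which has rank $21$ and discriminant $2d$. For each $s$, the special points thus fill a dense subset of a divisor in $\cM_m$, and different values of $s$ give different divisors. Infinitely many divisors are Zariski dense in the irreducible variety $\cM_m$. Finally, $T\to\cM_m$ has equidimensional fibers.
\end{proof}

We now prove our main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0\in T$ be special. By Theorem~\ref{thm:special}(1), the relative Hilbert scheme of $\cY/T$ is smooth over $T$ along the connected component $M(a)$ of its fiber over $0$. Over an \'etale neighborhood $T'$ of $0$, this component extends to an open and closed subscheme $\cF$, smooth and projective over $T'$. After shrinking $T'$, all points of $\cF$ are $m$-planes and the Pl\"ucker class is relatively ample. The fibers are deformations of $M(a)$. They are therefore hyperk\"ahler of K3$^{[m+1]}$ type, with $g$ as in Theorem~\ref{thm:special}(3).

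Consider the space of genus zero stable maps of $\lambda$-degree one to the fibers of $\cY$ over $T'$. Such maps have domain $\bP^1$ and no automorphisms. This space is proper over $T'$, and it is smooth over $T'$ along the special fiber by Theorem~\ref{thm:special}(2). The relative Grassmannian of lines in the $m$-planes of $\cF$ maps to it, and this map is an isomorphism on the special fiber. Shrinking $T'$ again, it is an isomorphism.

Thus ({\bf HS}) holds over an open subset $T^\circ\subset T$ containing all special points. Since $F$ is not uniruled, $F_1(Y)\to F$ is the maximal rationally connected fibration. Hence the component $F$ is determined by $Y$, and the families $\cF$ glue over $T^\circ$. Statement ({\bf AJ}) is invariant under deformation, so it follows from Theorem~\ref{thm:special}(4).

The lattices $H^2(X,\bZ)_\prim$ and $H^2(F,\bZ)_\prim$ are both isometric to $\Lambda^\perp$. They define two period maps from $T^\circ$ to the quotient of the period domain of $\Lambda^\perp$ by $\mathrm O(\Lambda^\perp)$. Both maps are algebraic by Borel's theorem \cite{Borel}. At a special point, both Hodge structures are $\Lambda^\perp\subset\widetilde H(S,\bZ)$. By Lemma~\ref{lem:dense}, the two maps coincide, which gives the Hodge isometry. In particular, the periods of $(F,g)$ vary in $20$ dimensions. By generic smoothness and the local Torelli theorem, the family is locally complete over a dense open subset of $T^\circ$. This proves ({\bf LC}).

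Finally, let $\Pi\subset Y$ be any $m$-plane. Its lines give a morphism
\[
\Gr(2,m+1)\to F_1(Y)\to F.
\]
The Grassmannian has Picard number one, so this morphism is constant or finite. It has no nonzero holomorphic two-form, so the image is isotropic. In the finite case we get $2(m-1)\leq m+1$, that is, $m\leq3$. For $m\geq4$, all lines of $\Pi$ therefore lie in a single $m$-plane of $F$, which must be $\Pi$. Hence $F=F_m(Y)$.
\end{proof}

\end{document}
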